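\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage{tikz}
\usepackage[square]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\inw}{\mathrm{in}}
\newcommand{\outw}{\mathrm{out}}
\newcommand{\Cscr}{\mathcal{C}}
\newcommand{\Lscr}{\mathcal{L}}
\newcommand{\Sscr}{\mathcal{S}}
\newcommand{\Wscr}{\mathcal{W}}

\begin{document}

\title{An approximation ratio below 6 for Asymmetric TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an algorithm for the \textsc{Asymmetric TSP} with approximation ratio less than $5.85$;
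the best previous ratio was about $12.26$.
For unweighted digraphs, we lower the ratio from about $5.83$ to $4$.
Both guarantees are relative to the standard LP relaxation and hence bound its integrality ratio.
Better guarantees for the path versions follow as well.
\end{abstract}

\section{Introduction}

An instance of the \textsc{Asymmetric Traveling Salesman Problem} (ATSP) is a strongly connected digraph $G=(V,E)$
with costs $c:E\to\mathbb{R}_{\ge 0}$.
A multi-set $F$ of edges is a \emph{tour} if $(V,F)$ is Eulerian and connected, and the goal is to find a cheapest tour.
The case of unit costs is called \textsc{Asymmetric Graph TSP}.

A constant approximation ratio was first achieved by \citet{Sve15} for unit costs and by \citet{SveTV20} in general.
The general ratio then went down from $506$ to $22+\epsilon$ (\citet{TraV22}), to $17+\epsilon$ (\citet{TraV25}),
and to less than $14.7$ (\citet{Vyg26}).
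Recently, \citet{HajY26} obtained $6+\sqrt2+\sqrt{15+6\sqrt2}+\epsilon\approx 12.26$.
For unit costs, the best known ratio is $3+2\sqrt2+\epsilon\approx 5.83$, due to \citet{Vyg26}.
All these guarantees refer to the linear program
\begin{equation}
\label{eq:lp}
\begin{array}{@{}lrcll}
\multicolumn{2}{@{}l}{\min \ \sum_{e\in E} c(e) x_e} & & & \\[1mm]
\mbox{subject to} & x(\delta(U)) &\ge& 2 & (\emptyset\ne U\subsetneq V) \\
& x(\delta^+(v)) &=& x(\delta^-(v)) & (v\in V) \\
& x_e & \ge & 0 & (e\in E),
\end{array}
\end{equation}
whose value we denote by $\LP$. So do ours, which are therefore also new upper bounds on its integrality ratio:

\begin{theorem}\label{thm:mainatsp}
Let $\gamma^*\in(2.843,\,2.844)$ be defined by $\gamma^*\ln(\gamma^*/2)=1$.
For every strongly connected digraph $G=(V,E)$ with costs $c:E\to\mathbb{R}_{\ge 0}$,
a tour of cost at most $(3+\gamma^*)\cdot\LP$ can be computed in deterministic polynomial time.
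For unit costs, we can compute a tour with at most $\LP+3|V|\le 4\cdot\LP$ edges.
\end{theorem}

The works above rely on Svensson's algorithm, which computes one subtour cover after another and merges components gradually.
We do not use that algorithm, nor the reduction to vertebrate pairs.
Instead, we delete a long path, split the rest into strongly connected components, and recurse.
This yields a laminar family of \emph{regions} whose diameters sum to at most $\LP$.
We then connect the paths of all regions simultaneously, by rounding a single circulation.

Several ingredients come from earlier work.
\citet{Sve15} forced an integral circulation to cross a cut by diverting one unit of flow through an auxiliary node;
he did this for disjoint sets, and we do it for nested ones.
\citet{TraV22} paid for the paths through a set with the dual weight that one long path in this set visits.
Routing the flow that enters a tight set towards a vertex already visited, and doubling the LP solution so that one of two kinds of flow
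amounts to a full unit, are ideas from the witness flows of \citet{SveTV20}.
Paths from the exits of a set back to its entries appear in \citet{TraV22} and in \citet{HajY26},
and the latter also include the cost of repair paths in the objective function of the rounding step.

\section{Strongly Laminar Instances and Their Regions}

This section recalls the two known results on ATSP that we need for Theorem~\ref{thm:mainatsp} and introduces our decomposition.
We assume that $G$ has $n\ge2$ vertices and no loops, and we write $\dist(u,v)$ for the minimum cost of a $u$-$v$-path in $G$.
Every feasible solution $x$ to \eqref{eq:lp} satisfies $x(\delta^+(U))=x(\delta^-(U))\ge1$ for $\emptyset\ne U\subsetneq V$.

\subsection{Reduction to Strongly Laminar Instances}

\paragraph{Strongly laminar instances.}
Such an instance is a quadruple $(G,\Lscr,x,y)$.
Here $G$ is strongly connected, $x$ is a feasible solution to \eqref{eq:lp},
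and $\Lscr$ is a laminar family of vertex sets with weights $y_L\ge 0$.
For each $L\in\Lscr$, the graph $G[L]$ is strongly connected and $x(\delta(L))=2$.
The costs are $c(e)=\sum_{L\in\Lscr:\,e\in\delta(L)}y_L$, and thus $\LP=c(x)=\sum_{L\in\Lscr}2y_L$.

\begin{theorem}[\citet{TraV22}]\label{thm:reduction}
Let $\alpha\ge1$. If a tour of cost at most $\alpha\cdot\LP$ can be computed in polynomial time for all strongly laminar instances,
then this can be done for all ATSP instances.
\end{theorem}

\begin{proposition}[\citet{TraV22}]\label{prop:nice}
Let $G'$ be a strongly connected digraph and $\Lscr'$ a laminar family of sets that induce strongly connected subgraphs of $G'$.
For any vertices $u$ and $v$, one can find in polynomial time a $u$-$v$-path in $G'$
that enters each set of $\Lscr'$ at most once and leaves it at most once.
\end{proposition}

\paragraph{Node-weighted instances.}
An instance is \emph{node-weighted} if $c(e)=y_{\{v\}}+y_{\{w\}}$ for all $e=(v,w)\in E$ and some $y\ge0$.
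Unit costs arise from $y\equiv\frac12$.
For these instances we let $\Lscr$ consist of all singletons and let $x$ be any optimum solution to \eqref{eq:lp}.
The singleton cuts need not be tight, but we still have $\sum_{L\in\Lscr}2y_L\le c(x)=\LP$.
Tightness will not be used before Section~\ref{sec:general}.

\paragraph{Main result.}
By Theorem~\ref{thm:reduction}, the following implies Theorem~\ref{thm:mainatsp}.

\begin{theorem}\label{thm:main}
We can compute in polynomial time
\begin{enumerate}
\item[\textup{(a)}] a tour of cost at most $\LP+3\sum_{v\in V}2y_{\{v\}}\le4\cdot\LP$ for any node-weighted instance;
\item[\textup{(b)}] a tour of cost at most $(3+\gamma^*)\cdot\LP$ for any strongly laminar instance.
\end{enumerate}
\end{theorem}

\subsection{High-Level Description of the Algorithm}

The algorithm has three steps.
\begin{enumerate}
\item Compute the regions and a path $P_S$ in each region $S$. The vertex sets of these paths partition $V$.
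\item Turn $x$ into a circulation in an auxiliary network.
\item For every region $S\ne V$, let one unit of the flow that crosses the boundary of $S$ make a detour along $P_S$.
Round the result to an integral circulation and map it back to $G$.
\end{enumerate}
Step~1 is described next, and Step~3 in Section~\ref{sec:rounding}.
For node-weighted instances, Step~2 does nothing.
In general, it is needed to make the output connected (Section~\ref{sec:general}).
It has two parameters, a scaling factor and an orientation, which we choose in Section~\ref{sec:cost}.

\subsection{Details of the Decomposition}\label{sec:regions}

\paragraph{Regions.}
We define the family $\Sscr$ of \emph{regions} recursively, beginning with $V$.
Each region $S$ will have the property that $G[S]$ is strongly connected and $\Lscr\cup\{S\}$ is laminar.
Given $S$, choose $u_S,v_S\in S$ with $\dist(u_S,v_S)$ maximum.
Let $P_S$ be a $u_S$-$v_S$-path obtained from Proposition~\ref{prop:nice} for $G[S]$ and $\{L\in\Lscr:L\subseteq S\}$;
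it may consist of a single vertex. Set
\[
\Lscr_S \ := \ \bigl\{L\in\Lscr : L\subseteq S,\ L\cap V(P_S)\ne\emptyset\bigr\}
\qquad\text{and}\qquad
\omega_S \ := \ \sum_{L\in\Lscr_S}2y_L .
\]
Delete from $G[S]$ the vertices of $P_S$ and all edges in $\bigcup_{L\in\Lscr_S}\delta(L)$.
The vertex sets of the strongly connected components of the remaining graph are regions, the \emph{children} of $S$.

To verify that a child $S'$ does not cross any $L\in\Lscr$, it suffices to consider $L\subseteq S$.
If $L\in\Lscr_S$, then $\delta(L)$ was deleted, so $S'\subseteq L$ or $S'\cap L=\emptyset$.
Otherwise, neither $L$ nor any subset of $L$ meets $P_S$.
Then no vertex or edge of $G[L]$ was deleted, so $L$ is contained in a child of $S$.

Hence $\Lscr\cup\Sscr$ is laminar. The sets $V(P_S)$ for $S\in\Sscr$ partition $V$, and in particular $|\Sscr|\le n$.

\paragraph{Owner.}
The \emph{owner} $R(U)$ of a nonempty set $U\subseteq V$ is the smallest region containing $U$.
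Let $K$ be a member of $\Lscr$ or a singleton, and let $S\supseteq K$ be a region.
We have just seen that $K$ lies in a child of $S$ unless it meets $P_S$. Therefore
\begin{equation}\label{eq:owner}
K\cap V(P_S)\ne\emptyset \quad\Longleftrightarrow\quad R(K)=S .
\end{equation}
So the families $\Lscr_S$ partition $\Lscr$, which gives
\begin{equation}\label{eq:sumomega}
\sum_{S\in\Sscr}\omega_S \ = \ \sum_{L\in\Lscr}2y_L \ \le \ \LP .
\end{equation}
Among the cuts $\delta(L)$ with $L\in\Lscr$, the path $P_S$ crosses only those with $L\in\Lscr_S$, each at most twice. Thus
\begin{equation}\label{eq:diameter}
\dist(u,v) \ \le \ \dist(u_S,v_S) \ \le \ c(E(P_S)) \ \le \ \omega_S \qquad\text{for all } u,v\in S .
\end{equation}

\paragraph{Blocks.}
Let $\Wscr:=\{L\in\Lscr:|L|\ge2\}\cup\{V\}$.
The \emph{blocks} of $W\in\Wscr$ are the maximal proper subsets of $W$ that belong to $\Lscr$ or are singletons.
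They partition $W$ and induce strongly connected subgraphs.
Let $\Sscr_W$ be the set of regions $S\subsetneq W$ that are unions of blocks of $W$.
By laminarity, each region $S\ne V$ belongs to $\Sscr_W$ for exactly one $W$,
namely the smallest $W\in\Wscr$ with $S\subsetneq W$.

All our connectivity arguments rest on the second part of the next lemma.

\begin{lemma}\label{lem:blocks}
Let $W\in\Wscr$, and let $U$ be a nonempty union of blocks of $W$.
Then $R(U)\in\Sscr_W\cup\{R(W)\}$.
If $G[U]$ is strongly connected, then $W$ has a block $K\subseteq U$ with $R(K)=R(U)$.
\end{lemma}

\begin{proof}
Let $S:=R(U)$. If $W\subseteq S$, then $S=R(W)$.
Otherwise $S\subsetneq W$ by laminarity. Since $S$ contains a block and crosses none, we then have $S\in\Sscr_W$.

Now let $G[U]$ be strongly connected, and suppose that no block in $U$ has owner $S$.
Then $U$ is disjoint from $P_S$ by \eqref{eq:owner}.
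If an edge of $G[U]$ belongs to $\delta(L)$ for some $L\in\Lscr$, then $L$ is a subset of a block in $U$, so $L\notin\Lscr_S$.
Hence nothing of $G[U]$ is deleted when we form the children of $S$.
So $U$ lies in a child of $S$, contradicting $S=R(U)$.
\end{proof}

\section{Connecting All Regions in One Rounding Step}\label{sec:rounding}

The idea is easiest to see for node-weighted instances, where only vertices are deleted in the construction of the regions.
A closed walk that visits a region $S$ and a vertex outside $S$ must then meet $P_{S'}$,
where $S'\supsetneq S$ is the smallest region containing $S$ and the walk.
So we get a tour if every path $P_S$ with $S\ne V$ lies on a closed walk that leaves $S$.
At least one unit of $x$ enters $S$, and by \eqref{eq:diameter} this unit can make a detour along $P_S$ at cost at most $3\omega_S$.
The same flow can make detours for many nested regions in a row.
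Therefore we pay for $x$ only once, however deep the recursion is.

\subsection{Rounding Lemma}

\paragraph{Networks.}
A \emph{network} is a digraph $N$, possibly with loops and parallel arcs.
We speak of its \emph{nodes} and \emph{arcs} to distinguish them from the vertices and edges of $G$.
Each node has a \emph{location} in $V$.
Each arc comes with a walk in $G$ from the location of its tail to the location of its head,
and its cost is the cost of this walk.
So a circuit in $N$ yields a closed walk in $G$ of the same cost.

\paragraph{Stops.}
Let $z$ be a circulation in $N$.
A \emph{schedule} for $z$ specifies, for each region $S\ne V$, a set $A_S$ of arcs with $z(A_S)\ge1$,
and for each $a\in A_S$ a \emph{stop} for $S$, that is, an occurrence of a vertex of $S$ on the walk of $a$.
The stops on an arc are ordered as they appear on its walk, and the schedule says how to break ties.

\paragraph{Gates and pieces.}
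For each region $S\ne V$, we create a new node $g_S$ with location $v_S$, the \emph{gate} of $S$.
Consider an arc $a$ from $p$ to $q$ with stops for $S_1,\ldots,S_j$, in this order ($j\ge0$).
A \emph{piece} of $a$ is an arc from any member of the sequence
\[
p,\ g_{S_1},\ \ldots,\ g_{S_j},\ q
\]
to any later member. Its walk follows the walk of $a$, with two modifications.
If the piece starts at a gate $g_S$, it begins with a shortest path from $v_S$ to the stop for $S$ and follows $a$ from there.
If it ends at a gate $g_{S'}$, it follows $a$ only up to the stop for $S'$, takes a shortest path to $u_{S'}$, and traverses $P_{S'}$.
Let $N^+$ be the network that consists of the nodes of $N$, the gates, and the pieces of all arcs $a$ with $z_a>0$.

\begin{lemma}\label{lem:rounding}
Given a network $N$, a circulation $z$, and a schedule, we can compute in polynomial time a set $\Cscr$ of circuits in $N^+$
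that covers all gates and has total cost at most $c(z)+3\sum_{S\in\Sscr\setminus\{V\}}\omega_S$.
\end{lemma}

\begin{proof}
For $\theta\in(0,1]$, call $g_S$ open if $\theta\le 1/z(A_S)$.
For each arc $a$, send $z_a$ units along pieces of $a$ from its tail to its head, visiting exactly the open gates $g_S$ with $a\in A_S$.
This is a circulation in $N^+$.
Each visit to a gate $g_S$ inserts a closed walk into the walk of $a$, consisting of $P_S$ and two shortest paths between vertices of $S$.
By \eqref{eq:diameter}, this closed walk costs at most $3\omega_S$.

Now average over a uniformly distributed $\theta$.
We obtain a circulation that sends exactly one unit through every gate and costs at most $c(z)+3\sum_{S\ne V}\omega_S$.
Finding a cheapest circulation with one unit through every gate is a minimum-cost flow problem with integral bounds,
so we can compute an integral optimum in polynomial time.
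Decompose it into circuits, and keep the fewer than $n$ circuits that contain a gate.
\end{proof}

\paragraph{Output.}
Given $\Cscr$, we output the multi-set $F$ that consists of the edges of the closed walks of all circuits in $\Cscr$,
of $P_V$, and of a shortest $v_V$-$u_V$-path.
Then $F$ is Eulerian and contains all paths $P_S$. By \eqref{eq:diameter},
\begin{equation}\label{eq:costF}
c(F) \ \le \ c(z)+3\sum_{S\in\Sscr}\omega_S .
\end{equation}
We call a node \emph{used} if it lies on a circuit of $\Cscr$.
Two paths, used nodes, or circuits of $\Cscr$ are \emph{joined} if they lie in the same connected component of $(V,F)$;
here a node stands for its location and a circuit for its closed walk.
If every path $P_S$ with $S\ne V$ is joined to the path of a strictly larger region,
then all paths are joined to $P_V$, and $F$ is a tour.

\subsection{Node-Weighted Instances: Proof of Theorem~\ref{thm:main}(a)}\label{sec:nodeweighted}

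Let $N:=G$, $z:=x$, and $A_S:=\delta^-(S)$.
On an edge $e=(v,w)$, all stops are at $w$, and larger regions come first.
The cost bound follows from \eqref{eq:costF} and \eqref{eq:sumomega}. We show that $F$ is a tour.

Let $S\ne V$ be a region, and let $C\in\Cscr$ contain $g_S$.
Associate the set $\{v\}$ with a node $v\in V$ and the set $S'$ with a gate $g_{S'}$.
Let $U$ be the union of the sets associated with the nodes of $C$.
Each of these sets induces a strongly connected subgraph.
A piece of $e=(v,w)$ leads either from $\{v\}$ to a set containing $w$, or from a set to a subset.
Hence $G[U]$ is strongly connected.
The predecessor of $g_S$ on $C$ is a vertex outside $S$ or the gate of a larger region, so $R(U)\supseteq U\supsetneq S$.

By Lemma~\ref{lem:blocks} for $W=V$, some $v\in U$ has $R(\{v\})=R(U)$, and $v$ lies on $P_{R(U)}$ by \eqref{eq:owner}.
If $v$ is a node of $C$, then $C$ is joined to $P_{R(U)}$.
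Otherwise $v\in S'$ for a gate $g_{S'}$ on $C$.
Then $R(U)=R(\{v\})\subseteq S'\subseteq U$, so $S'=R(U)$, and again $C$ is joined to $P_{R(U)}$.
In both cases, $P_S$ is joined to the path of a strictly larger region. \qed

\section{A Network for General Instances}\label{sec:general}

In general, we also delete the edges of the cuts $\delta(L)$ when we form regions.
A closed walk can leave a region through such an edge without meeting the path of a larger region.
To repair this, we build a network in which everything that enters a set $W\in\Wscr$ is joined to $P_{R(W)}$.

Fractionally, all flow that enters $W$ can be led to $P_{R(W)}$.
However, gates and blocks mix this flow with other flow, and after rounding it could turn around and leave $W$ too early.
We distinguish two kinds of regions.
In an \emph{active} region, enough flow is heading for $P_{R(W)}$ to supply the gate, and mixing will be harmless.
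In a \emph{passive} region there is little such flow, and we can afford to take it past the region on separate arcs.

\subsection{Active and Passive Regions}\label{sec:active}

\paragraph{Strands.}
For $W\in\Wscr$, let $G_W$ result from $G$ by contracting each block of $W$ and, if $W\ne V$,
contracting $V\setminus W$ to a vertex $o$; loops are removed.
We regard the regions in $\Sscr_W$ also as vertex sets of $G_W$.
By Lemma~\ref{lem:blocks} for $U=W$, we can fix a block $K_W$ with $R(K_W)=R(W)$. It lies in no region of $\Sscr_W$.

We write $x$, restricted to $G_W$, as a weighted sum of $O(|E|)$ paths and circuits, which we call \emph{strands}.
For $W=V$ we take circuits only.
For $W\ne V$, the max-flow min-cut theorem yields $o$-$K_W$-paths of total weight~$1$ that respect the capacities $x$;
these are the \emph{in-paths}.
They saturate all edges leaving $o$ because $x(\delta^-(W))=1$.
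The rest of $x$ is a $K_W$-$o$-flow of value~$1$.
It decomposes into $K_W$-$o$-paths, the \emph{out-paths}, and circuits that avoid $o$.

\paragraph{Links.}
Every region other than $V$ will be either \emph{active} or \emph{passive}, such that for all $W\in\Wscr$:
\begin{equation}\label{eq:upward}
\text{if $S,S'\in\Sscr_W$ with $S\subseteq S'$ and $S$ is active, then $S'$ is active.}
\end{equation}
A passive region in $\Sscr_W$ is \emph{outermost} if no other passive region in $\Sscr_W$ contains it.
A block of $W$ is \emph{passive} if it lies in a passive region of $\Sscr_W$, and \emph{active} otherwise.
In particular, $K_W$ is always active.
By Lemma~\ref{lem:blocks} and \eqref{eq:upward}, the owner of a passive block is a passive region in $\Sscr_W$,
and the owner of an active block is $R(W)$ or an active region in $\Sscr_W$.

A \emph{link} in $G_W$ is a subwalk of a strand, with at least one edge, that begins at $o$ or at an active block,
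ends at an active block, and has only passive blocks as inner vertices.
It inherits the weight of its strand, and links of different strands count as different.
Note that the following are partitioned into links:
every in-path, every circuit strand that contains an active block, and every out-path up to its last active block.
There are no other links.

The \emph{load} $\lambda_S$ of a passive region $S\in\Sscr_W$ is the total weight of the links in $G_W$ that visit $S$.

\begin{lemma}\label{lem:excursion}
Let $S\in\Sscr_W$. Consider a walk in $G_W$ that avoids $o$, begins and ends in $S$,
and has at least one inner vertex but none in $S$.
Then it has an inner vertex $K$ such that $R(K)$ contains $S$ and the entire walk.
If $S$ is active or outermost passive, then $K$ is active; so no link returns to such a region after leaving it.
\end{lemma}

\begin{proof}
Let $U$ be the union of $S$ and the blocks on the walk. Then $G[U]$ is strongly connected.
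Lemma~\ref{lem:blocks} yields a block $K\subseteq U$ with $R(K)=R(U)\supsetneq S$.
So $K$ is not contained in $S$ and must be an inner vertex.
Every region that contains $K$ is a proper superset of $S$.
If $S$ is active or outermost passive, no passive region in $\Sscr_W$ is a proper superset of $S$, so $K$ is active.
\end{proof}

\paragraph{Activation.}
Let $\gamma\ge2$ be a parameter. We classify the regions as follows, breaking ties by a fixed rule that does not depend on $\gamma$.
\begin{quote}
Initially, all regions other than $V$ are passive.
As long as there is an outermost passive region with load at least $\frac1\gamma$,
make one with maximum load active, and update the links and the loads.
\end{quote}
This maintains \eqref{eq:upward}.

\begin{lemma}\label{lem:activation}
The load of a region does not decrease while the region is passive.
At the end, we have $\lambda_S<\frac1\gamma$ for every passive region $S$,
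and for every active region $S\in\Sscr_W$, the links in $G_W$ that contain an edge of $\delta^+(S)$ have total weight at least $\frac1\gamma$.
\end{lemma}

\begin{proof}
When blocks become active, every link stays as it is or is cut into several links, and new links may appear.
This shows the first statement.
The second holds because the load of a passive region is at most the load of the outermost passive region in the same $\Sscr_W$ that contains it.
Just before $S$ becomes active, links of total weight at least $\frac1\gamma$ visit $S$.
Each of them ends at an active block and hence contains an edge of $\delta^+(S)$.
This edge belongs to one of the final links into which the link is cut.
\end{proof}

The rest of this section proves:

\begin{theorem}\label{thm:gamma}
Given a strongly laminar instance and a rational $\gamma\ge2$, we can compute in polynomial time a tour of cost at most
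\begin{equation}\label{eq:gammabound}
(3+\gamma)\cdot\LP \ + \ 2\gamma\sum_{S\textup{ passive}}\lambda_S\,\omega_S ,
\end{equation}
where the passive regions and their loads are those at the end of the activation procedure.
\end{theorem}

\subsection{Shortcuts and Return Arcs}\label{sec:network}

\paragraph{Ports.}
We begin with a subdivision of $G$.
For $W\in\Wscr$ and $e\in\delta(W)$, we create a node $(e,W)$.
Every vertex $v$ is a node too, and we also denote it by $(e,\{v\})$ for any edge $e\in\delta(v)$.
A node $(e,K)$ is a \emph{port} of $K$, and its location is the endpoint of $e$ in $K$.
It is an \emph{entry} of $K$ if $e\in\delta^-(K)$ and an \emph{exit} of $K$ if $e\in\delta^+(K)$.

For each $W\in\Wscr$ and each edge $e$ of $G_W$, we create an arc $a_W(e)$ as follows.
\begin{itemize}
\item If $e$ leads from a block $K$ to a block $K'$, the arc leads from $(e,K)$ to $(e,K')$, and its walk is $e$.
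\item If $e$ leads from $o$ to a block $K$, the arc leads from $(e,W)$ to $(e,K)$, and its walk has no edge.
\item If $e$ leads from a block $K$ to $o$, the arc leads from $(e,K)$ to $(e,W)$, and its walk has no edge.
\end{itemize}
The arcs created for an edge $e=(v,w)$ form a $v$-$w$-path of cost $c(e)$.
Sending $\gamma x_e$ units along this path, for all $e\in E$, yields a circulation of cost $\gamma\cdot\LP$.

\paragraph{Segments.}
Let $Q$ be a link in $G_W$, with edges $e_0,\ldots,e_m$ and inner vertices $K_1,\ldots,K_m$ in this order ($m\ge0$).
We partition $K_1,\ldots,K_m$ into \emph{segments} from left to right.
If $K_i$ is the first block not yet covered, the next segment is $K_i,\ldots,K_j$,
where $j\le m$ is maximum such that $K_i,\ldots,K_j\subseteq R(K_i)$.
We call the passive region $R(K_i)$ the \emph{region of the segment}.
An edge of $Q$ is \emph{separating} unless it connects two blocks of the same segment.
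In particular, $e_0$ and $e_m$ are separating.

\begin{lemma}\label{lem:segments}
Let $Q$ be a link in $G_W$ and $S\in\Sscr_W$ a passive region.
Then $Q$ has at most one separating edge in $\delta^-(S)$ and at most one segment with region $S$.
\end{lemma}

\begin{proof}
By a visit we mean a maximal sequence of consecutive blocks of $Q$ that lie in $S$.
Consider any visit except the first, and apply Lemma~\ref{lem:excursion} to the part of $Q$ from the previous visit to this one.
We get a block $K$ between the two visits such that $R(K)$ contains $S$ and all blocks between them.
The region of the segment containing $K$ is a superset of $K$ and hence of $R(K)$.
So this segment extends at least to the end of the visit under consideration.
Therefore this visit is not entered by a separating edge, and no segment begins in it.

The first visit is entered by a single edge.
A segment with region $S$ must begin in this visit and then extends to its end, so there is at most one.
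\end{proof}

\paragraph{Rerouting the links.}
For every $W\in\Wscr$ and every link $Q$ in $G_W$, with weight $\mu$ and notation as above, we change the circulation in three ways;
see Figure~\ref{fig:link}.
\begin{itemize}
\item For each separating edge $e$ of $Q$, decrease the flow on $a_W(e)$ by $\gamma\mu$.
\item For each segment $K_i,\ldots,K_j$, add a \emph{return arc} from $(e_j,K_j)$ to $(e_{i-1},K_i)$ with flow $\gamma\mu$.
Its walk is a shortest path, and its \emph{region} is $R(K_i)$.
\item Add a \emph{shortcut} from the tail of $a_W(e_0)$ to the head of $a_W(e_m)$ with flow $\gamma\mu$.
\end{itemize}
To define the walk of the shortcut, call an edge of $Q$ a \emph{main edge} unless both its endpoints lie in the same passive region of $\Sscr_W$.
The edges $e_0$ and $e_m$ are main edges, and all main edges are separating.
The shortcut follows the walks of the arcs $a_W(e)$ for the main edges $e$, in their order on $Q$,
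and connects consecutive ones by shortest paths.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[>=latex, line width=0.7pt,
  blk/.style={circle,draw,fill=white,inner sep=1pt,minimum size=7mm,font=\small}]
\draw[rounded corners,gray,fill=gray!8] (1.0,-1.05) rectangle (7.0,1.0);
\draw[rounded corners,gray,fill=gray!18] (1.25,-0.9) rectangle (3.85,0.75);
\draw[rounded corners,gray,fill=gray!8] (7.7,-1.05) rectangle (9.1,1.0);
\node at (2.55,0.5) {\small $S'$};
\node at (5.6,0.7) {\small $S$};
\node at (8.1,0.7) {\small $S''$};
\node[blk,fill=black!60] (A) at (-0.2,0) {};
\node[blk] (K1) at (1.8,0) {$K_1$};
\node[blk] (K2) at (3.3,0) {$K_2$};
\node[blk] (K3) at (4.9,0) {$K_3$};
\node[blk] (K4) at (6.4,0) {$K_4$};
\node[blk] (K5) at (8.4,0) {$K_5$};
\node[blk,fill=black!60] (B) at (10.3,0) {};
\draw[->,dashed] (A) -- (K1);
\draw[->] (K1) -- (K2);
\draw[->,dashed] (K2) -- (K3);
\draw[->] (K3) -- (K4);
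\draw[->,dashed] (K4) -- (K5);
\draw[->,dashed] (K5) -- (B);
\draw[->,red!80!black] (K2) to[bend left=60] (K1);
\draw[->,red!80!black] (K4) to[bend left=60] (K3);
\draw[->,red!80!black] (K5) to[out=-50,in=-130,looseness=4] (K5);
\draw[->,blue] (A) .. controls (0.6,2.1) and (9.5,2.1) .. (B);
\end{tikzpicture}
\end{center}
\vspace*{-4mm}
\caption{A link between two active blocks (dark), where $R(K_1)=S'$, $R(K_3)=S$, and $R(K_5)=S''$.
Its flow on the separating edges (dashed) is replaced by a shortcut (blue) and three return arcs (red).
The flow inside the blocks is unaffected.\label{fig:link}}
\end{figure}

Let $N$ and $z$ be the resulting network and flow. They have polynomial size.

\begin{lemma}\label{lem:costz}
$z$ is a circulation with $c(z)\le\gamma\cdot\LP+2\gamma\sum_{S\textup{ passive}}\lambda_S\,\omega_S$.
For $W\in\Wscr$ and $e\in\delta^-(W)$, the arc $a_W(e)$ carries no flow.
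\end{lemma}

\begin{proof}
The links of a strand are edge-disjoint, so $z\ge0$.
For each link, the new arcs have the same multi-set of tails and the same multi-set of heads as the arcs of the separating edges.
So flow conservation is preserved.
An edge $e\in\delta^-(W)$ occurs in $G_W$ only as the first edge of in-paths.
It is then the first edge of a link and hence separating, so $a_W(e)$ loses all its flow.

Consider a link $Q$ of weight $\mu$.
By \eqref{eq:diameter} and Lemma~\ref{lem:segments}, its return arcs together cost at most $\sum_S\omega_S$,
where the sum is over the passive regions $S\in\Sscr_W$ that $Q$ visits.
Between two consecutive main edges, $Q$ stays in one outermost passive region,
and by Lemma~\ref{lem:excursion} these regions are distinct.
So the shortest paths in the shortcut also cost at most $\sum_S\omega_S$.
The rest of the shortcut is paid for by the flow that we remove from the arcs of the main edges.
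Thus $Q$ increases the cost by at most $2\gamma\mu\sum_S\omega_S$. Summing over all links yields the bound.
\end{proof}

\paragraph{Schedule.}
Let $W\in\Wscr$ and $S\in\Sscr_W$.
\begin{itemize}
\item If $S$ is active, let $A_S$ consist of the shortcuts of those links in $G_W$ that contain an edge $e\in\delta^+(S)$.
Then $z(A_S)\ge1$ by Lemma~\ref{lem:activation}.
On each such link, $e$ is unique by Lemma~\ref{lem:excursion}, connects two blocks, and is a main edge by \eqref{eq:upward}.
We place the stop for $S$ at the tail of this main edge.
Among regions with the same edge $e$, smaller regions come first.
\item If $S$ is passive, let $A_S:=\{a_W(e):e\in\delta^-(S)\}$.
By Lemmas~\ref{lem:segments} and~\ref{lem:activation},
\[
z(A_S) \ \ge \ \gamma\cdot x(\delta^-(S))-\gamma\lambda_S \ > \ \gamma-1 \ \ge \ 1 .
\]
We place the stop for $S$ at the head of $e$. Here larger regions come first.
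\end{itemize}
We apply Lemma~\ref{lem:rounding} and obtain $\Cscr$ and $F$.
By \eqref{eq:costF}, \eqref{eq:sumomega}, and Lemma~\ref{lem:costz}, the cost of $F$ is at most \eqref{eq:gammabound}.

\subsection{Connectivity: Proof of Theorem~\ref{thm:gamma}}

We say that the arcs $a_W(e)$, the shortcuts and return arcs of the links in $G_W$, and all their pieces have \emph{level}~$W$.
An arc of level $W$ begins at an entry of $W$, an exit of a block of $W$, or the gate of a region in $\Sscr_W$.
It ends at an exit of $W$, an entry of a block of $W$, or such a gate.
Let the \emph{interior} of $W$ consist of the ports and gates of all proper subsets of $W$.
It follows that all arcs leaving an entry of $W$ have level $W$,
and that a walk in $N^+$ can reach the interior of $W$ only from an entry of $W$ and can leave it only to an exit of $W$.

Since $S\subsetneq W\subseteq R(W)$ for all $S\in\Sscr_W$, parts (a) and (c) of the next lemma show that $F$ is a tour.
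This will complete the proof of Theorem~\ref{thm:gamma}.

\begin{lemma}\label{lem:connected}
For every $W\in\Wscr$, the following are joined to $P_{R(W)}$:
\begin{enumerate}
\item[\textup{(a)}] the path $P_S$ of every active region $S\in\Sscr_W$;
\item[\textup{(b)}] every used entry of $W$;
\item[\textup{(c)}] the path $P_S$ of every passive region $S\in\Sscr_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|W|$. For every block $K$ of $W$, we know that
\begin{equation}\label{eq:entries}
\text{every used entry of $K$ is joined to $P_{R(K)}$.}
\end{equation}
Indeed, this is the induction hypothesis (b) if $|K|\ge2$, and it follows from \eqref{eq:owner} if $|K|=1$.

\medskip\noindent
(a) Let $S\in\Sscr_W$ be active.
The circuit of $\Cscr$ through $g_S$ leaves this gate on a piece of the shortcut of some link $Q$.
Let $e$ be the edge on which $Q$ leaves $S$.
If the piece ends at a gate $g_{S'}$, we call $S'$ the \emph{successor} of $S$.
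Otherwise it ends at an entry of the last block $K$ of $Q$, and the successor is $S':=R(K)$.
In both cases, $S'$ is $R(W)$ or an active region in $\Sscr_W$, and $P_S$ is joined to $P_{S'}$ (in the second case by \eqref{eq:entries}).

By the order of the stops, either $S'\supsetneq S$, or $S'$ contains a block that $Q$ visits after $e$.
Such a block is outside $S$ by Lemma~\ref{lem:excursion}.
Hence $S'\not\subseteq S$, and some subwalk of $Q$, possibly without edges, leads from $S$ to $S'$.
All inner vertices of this subwalk are passive blocks.

It suffices to show that repeatedly passing to the successor leads to $R(W)$.
Suppose not. Then there are active regions $S_1,\ldots,S_k,S_{k+1}=S_1$ in $\Sscr_W$ such that $S_{i+1}$ is the successor of $S_i$ for all~$i$.
Let $U$ be the union of these regions and the passive blocks on the $k$ connecting subwalks.
Then $G[U]$ is strongly connected, and Lemma~\ref{lem:blocks} yields a block $K\subseteq U$ with $R(K)=R(U)$.
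Every region containing $K$ contains $S_1$, so $K$ is active by \eqref{eq:upward}.
Hence $K\subseteq S_i$ for some $i$. But then $S_{i+1}\subseteq R(U)=R(K)\subseteq S_i$, a contradiction.

\medskip\noindent
(b) By Lemma~\ref{lem:costz}, every arc of $N^+$ that leaves an entry of $W$ is a piece of a shortcut of level $W$.
It ends at the gate of an active region in $\Sscr_W$ or at an entry of an active block.
So (b) follows from (a) and \eqref{eq:entries}.

\medskip\noindent
(c) Let $S\in\Sscr_W$ be passive. We may assume that (c) holds for all larger passive regions in $\Sscr_W$.
Let $C\in\Cscr$ contain $g_S$.
If $C$ contains an entry of $W$, an entry of an active block of $W$, or the gate of an active region in $\Sscr_W$,
we are done by (a), (b), and \eqref{eq:entries}. So assume it contains none of these.

Then $C$ stays in the interior of $W$.
It consists of arcs of level $W$ and of passages through blocks, each leading from an entry of a block to an exit of the same block.
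None of its arcs of level $W$ is a piece of a shortcut.
Let $U$ be the union of
\begin{itemize}
\item the blocks of $W$ through which $C$ passes,
\item the regions in $\Sscr_W$ whose gates lie on $C$, and
\item the regions of the return arcs of level $W$ on $C$.
\end{itemize}
Each of these sets induces a strongly connected subgraph of $G$.
A piece of $a_W(e)$ on $C$ leads either from the block containing the tail of $e$ to a block or region containing its head,
or from a region to a subset.
A return arc has no stops and connects blocks inside its region.
Hence $G[U]$ is strongly connected.

The predecessor of $g_S$ on $C$ is the gate of a larger region or an exit of a block outside $S$. So $R(U)\supsetneq S$.
By Lemma~\ref{lem:blocks}, $R(U)\in\Sscr_W\cup\{R(W)\}$, and we already know that $P_{R(U)}$ is joined to $P_{R(W)}$.
It remains to show that $C$ is joined to $P_{R(U)}$.

By Lemma~\ref{lem:blocks}, there is a block $K\subseteq U$ with $R(K)=R(U)$.
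If $C$ passes through $K$, we apply \eqref{eq:entries}.
Otherwise $K$ lies in a region $S'$ of the second or third type in the list.
Then $R(U)=R(K)\subseteq S'\subseteq U$, so $S'=R(U)$.
If $g_{S'}$ lies on $C$, then the closed walk of $C$ traverses $P_{S'}$.
If $C$ contains a return arc with region $S'$, then this arc ends at an entry of a block with owner $S'$,
and we apply \eqref{eq:entries} again.
\end{proof}

\section{Cost of the Best Tour}\label{sec:cost}

For $\gamma=2$, the bound \eqref{eq:gammabound} is at most $7\cdot\LP$. We now reduce the contribution of the passive regions.

If we reverse all edges of $G$ and keep $\Lscr$, $x$, and $y$, we obtain a strongly laminar instance whose tours are the reversed tours of $G$.
For this instance we can use the same regions, with the reversed paths $P_S$ and the same numbers $\omega_S$.
We also use the same blocks $K_W$ and the reversed strands, so in-paths and out-paths exchange their roles.
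Thus we can apply Theorem~\ref{thm:gamma} in two \emph{orientations}.

\begin{lemma}\label{lem:orientation}
For $\gamma=2$, no region is passive in both orientations.
\end{lemma}

\begin{proof}
For $S\in\Sscr_W$, let $\inw(S)$ and $\outw(S)$ be the total weight of the in-paths and of the out-paths in $G_W$ that visit $S$,
both in the original orientation. These two functions are monotone with respect to inclusion.

Let $S$ be an outermost passive region in the original orientation. We claim that
\begin{equation}\label{eq:inout}
\inw(S) \ < \ \tfrac12 \ < \ \outw(S).
\end{equation}
The in-paths are partitioned into links, so $\inw(S)\le\lambda_S<\frac12$.
For the second inequality, consider an edge $e\in\delta^+(S)$ on a strand.
If the strand is an in-path, then $e$ lies on one of its links.
The same holds if the strand is a circuit, or an out-path that returns to $S$ after $e$,
because then an active block follows by Lemma~\ref{lem:excursion}.
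The only remaining case is that $e$ is the last edge of $\delta^+(S)$ on an out-path.
Each link leaves $S$ at most once, again by Lemma~\ref{lem:excursion}. Therefore
\[
1 \ \le \ x(\delta^+(S)) \ \le \ \lambda_S+\outw(S) \ < \ \tfrac12+\outw(S),
\]
which proves \eqref{eq:inout}.
By symmetry, $\outw(S')<\frac12<\inw(S')$ for every outermost passive region $S'$ in the reverse orientation.

If a region in $\Sscr_W$ were passive in both orientations, it would lie in two such regions $S,S'\in\Sscr_W$, and these would be nested.
But $S\subseteq S'$ contradicts $\outw(S)>\outw(S')$, and $S'\subseteq S$ contradicts $\inw(S')>\inw(S)$.
\end{proof}

So for $\gamma=2$, the better orientation yields a tour of cost at most $6\cdot\LP$.
This estimate is nearly tight only if most loads are close to $\frac12$,
and such regions become active when $\gamma$ is a little larger. We exploit this by averaging over $\gamma$.

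\paragraph{Proof of Theorem~\ref{thm:main}(b).}
Let $\rho:=\frac{\gamma^*}{\gamma^*+1}$.
Choose one of the two orientations uniformly at random.
Independently, let $\gamma=2$ with probability $\rho$, and let $\gamma$ have density $\rho/\gamma$ on $(2,\gamma^*]$.
This is a probability distribution because $\rho\bigl(1+\ln(\gamma^*/2)\bigr)=\rho(1+1/\gamma^*)=1$.
For $t\in[2,\gamma^*]$ we have
\begin{equation}\label{eq:partialmean}
\mathbb{E}\bigl[\gamma\cdot\mathbf{1}_{\gamma\le t}\bigr] \ = \ 2\rho+\rho(t-2) \ = \ \rho t .
\end{equation}

Fix an orientation and a region $S\ne V$.
The order in which regions are activated does not depend on $\gamma$; a larger $\gamma$ can only let the procedure run longer.
So the set $I$ of all $\gamma\in[2,\gamma^*]$ for which $S$ remains passive is empty or an interval containing~$2$.
In the latter case, let $t:=\sup I$, and write $\lambda_S(\gamma)$ for the final load of $S$ when $\gamma\in I$.
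By Lemma~\ref{lem:activation}, we have $\lambda_S(\gamma)\le\lambda_S(\gamma')<1/\gamma'$ for all $\gamma\le\gamma'$ in $I$.
Hence $\lambda_S(\gamma)\le1/t$ for all $\gamma\in I$, and \eqref{eq:partialmean} gives
\[
\mathbb{E}\bigl[\,2\gamma\,\lambda_S(\gamma)\cdot\mathbf{1}_{\gamma\in I}\bigr] \ \le \ 2\rho .
\]
By Lemma~\ref{lem:orientation}, $I$ is empty for at least one orientation.
Using \eqref{eq:partialmean} for $t=\gamma^*$ and \eqref{eq:sumomega}, the expected value of \eqref{eq:gammabound} is therefore at most
\[
(3+\rho\gamma^*)\cdot\LP+\sum_{S\in\Sscr}\rho\,\omega_S \ \le \ \bigl(3+\rho(\gamma^*+1)\bigr)\cdot\LP \ = \ (3+\gamma^*)\cdot\LP .
\]

To make the algorithm deterministic, run the activation procedure with parameter $3$ in each orientation,
and record the loads $\ell_1,\ell_2,\ldots$ of the regions at the moment they become active.
Suppose the run with parameter $\gamma\in[2,\gamma^*]$ performs $j$ activations.
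Then $\gamma':=\max\{2,1/\ell_1,\ldots,1/\ell_j\}$ is at most $\gamma$ and leads to the same $j$ activations.
So \eqref{eq:gammabound} is no larger for $\gamma'$ than for $\gamma$.
We apply Theorem~\ref{thm:gamma} to these at most $n$ values $\gamma'$ in each orientation and return the cheapest tour. \qed

\section{Final Remarks}

\subsection{Where Could One Gain More?}

The best known lower bound on the integrality ratio of \eqref{eq:lp} is $2$ (\citet{ChaGK06}),
and it also holds for unit costs (\citet{KohTV20}).
The largest term in both our upper bounds is the cost $3\omega_S$ of a detour.
It accounts for three paths, although only the middle one contributes to $\omega_S$.
One could try to make use of the other two as well.
The difficulty is that they are known only after rounding, while the children of $S$ must be fixed before.

\subsection{Path Version and Other Problems}

\paragraph{Path version.}
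\textsc{Asymmetric Path TSP} asks for a cheapest walk from $s$ to $t\ne s$ that visits all vertices.
\citet[Theorem~1.1]{Li26} showed that, for constants $\alpha>1$ and $\epsilon>0$,
an $\alpha$-approximation algorithm for ATSP yields an $(\alpha+\epsilon)$-approximation algorithm for this problem.
So Theorem~\ref{thm:mainatsp} gives the ratio $5.85$ here too, improving on the ratio of about $12.26$ by \citet{HajY26}.

This reduction does not bound the integrality ratio of the path LP,
in which $x\ge0$ is an $s$-$t$-flow of value~$1$ with $x(\delta^+(U))\ge1$ for all $\emptyset\ne U\subseteq V\setminus\{t\}$.
For this ratio we get a much smaller improvement.
Let $B$ be a nonempty connected Eulerian multi-subgraph of a strongly laminar instance.
We can let $B$ take the role of $P_V$, because \eqref{eq:diameter} for $S=V$ was needed only to pay for $P_V$ and for closing it up.
With $\gamma=2$ and the better orientation, Lemmas~\ref{lem:rounding} and~\ref{lem:costz}--\ref{lem:orientation}
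then extend $B$ to a tour at an additional cost of at most
\[
2\cdot\LP+4\sum_{S\in\Sscr\setminus\{V\}}\omega_S \ = \ 2\cdot\LP+4\sum_{L\in\Lscr:\,L\cap V(B)=\emptyset}2y_L .
\]
If $B$ meets all non-singleton sets of $\Lscr$, this is the guarantee of a $(\kappa,\eta)$-algorithm for vertebrate pairs with $(\kappa,\eta)=(2,4)$.
By \citet[Theorem~1.2]{HajY26}, such an algorithm yields the ratio
$\max\bigl\{3\kappa+\eta+2,\ 4\kappa+5-\frac{4\kappa+4}{2\kappa+\eta+2}\bigr\}$ relative to the path LP.
Hence its integrality ratio is at most $12$, where the previous bound was about $12.26$.

\paragraph{Unweighted path version.}
For unit costs, Section~\ref{sec:nodeweighted} applies almost unchanged.
Let $x$ be an optimum solution to the path LP; its value is $x(E)\ge n-1$.
Add a vertex $r$ and edges $(t,r)$ and $(r,s)$, each with cost $0$ and flow $1$. Then $x$ is feasible for \eqref{eq:lp}.
Take the single vertex $r$ as the path of the region $V\cup\{r\}$.
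All other regions are strongly connected in the original graph, where we also compute all shortest paths.
So a detour for $S$ has at most $3(|V(P_S)|-1)$ edges.
In Lemma~\ref{lem:rounding}, we also prescribe one unit of flow through $r$ and keep the circuit containing $r$.
The connectivity proof does not depend on the costs, so we get a tour that visits $r$ exactly once.
Removing $r$ leaves an $s$-$t$-walk through all vertices with at most $x(E)+3(n-1)\le4\,x(E)$ edges.
This bounds both the approximation ratio and the integrality ratio by $4$.
The previous bounds were $3+2\sqrt2+\epsilon$ (\citet{Li26}) and $5+2\sqrt2$ (\citet{ChrT26}), respectively.

\paragraph{Other problems.}
Theorem~\ref{thm:mainatsp} can be substituted wherever an ATSP algorithm serves as a black box;
see Chapter~17 of \citet{TraV25} for such applications.

\begin{thebibliography}{99}
\small

\bibitem[Charikar, Goemans, and Karloff(2006)]{ChaGK06}
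Charikar, M., Goemans, M.X., and Karloff, H. [2006]:
On the integrality ratio for the asymmetric traveling salesman problem.
Mathematics of Operations Research 31, 245--252.

\bibitem[Christalla and Traub(2026)]{ChrT26}
Christalla, M., and Traub, V. [2026]:
Approximation algorithms for Asymmetric Multi-Path TSP. arXiv:2611.26188.

\bibitem[Hajiaghayi and Yun(2026)]{HajY26}
Hajiaghayi, M., and Yun, C. [2026]:
A common improved bound for Asymmetric TSP and Path TSP. arXiv:2611.18498.

\bibitem[K\"ohne, Traub, and Vygen(2020)]{KohTV20}
K\"ohne, A., Traub, V., and Vygen, J. [2020]:
The asymmetric traveling salesman path LP has constant integrality ratio.
Mathematical Programming 183, 379--395.

\bibitem[Li(2026)]{Li26}
Li, H. [2026]:
Reducing Asymmetric Path TSP to Asymmetric TSP. arXiv:2611.21453.

\bibitem[Svensson(2015)]{Sve15}
Svensson, O. [2015]:
Approximating ATSP by relaxing connectivity.
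Proceedings of the 56th Annual IEEE Symposium on Foundations of Computer Science, 1--19.

\bibitem[Svensson, Tarnawski, and V\'egh(2020)]{SveTV20}
Svensson, O., Tarnawski, J., and V\'egh, L.A. [2020]:
A constant-factor approximation algorithm for the asymmetric traveling salesman problem.
Journal of the ACM 67, Article 37.

\bibitem[Traub and Vygen(2022)]{TraV22}
Traub, V., and Vygen, J. [2022]:
An improved approximation algorithm for the asymmetric traveling salesman problem.
SIAM Journal on Computing 51, 139--173. arXiv:1912.00670.

\bibitem[Traub and Vygen(2025)]{TraV25}
Traub, V., and Vygen, J. [2025]:
Approximation Algorithms for Traveling Salesman Problems. Cambridge University Press.

\bibitem[Vygen(2026)]{Vyg26}
Vygen, J. [2026]:
Better approximation guarantee for Asymmetric TSP. arXiv:2603.14334.

\end{thebibliography}

\end{document}
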